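# Acylindrically hyperbolic groups with strong Banach property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lafforgue proved that a group with strong property (T) has bounded orbits on every hyperbolic graph of bounded degree. We show that this fails without the bound on degree, even for acylindrical actions of finitely presented groups. More precisely, every finitely presented group embeds in a finitely presented acylindrically hyperbolic group that has strong property (T) with respect to all Banach spaces of non-trivial type. The construction uses Osin's separating cosets to make a carefully chosen free subgroup elliptic.

**MSC Subject Classification:** 20F65, 20F67, 22D55.

## 1. Introduction

A finitely generated group has *strong property (T)* if, in all of its Hilbert space representations of small exponential growth, a projection onto the invariant vectors is a uniform limit of averaging operators. It has *strong Banach property (T)* if the same holds for Banach spaces of non-trivial type. Precise definitions are given in Section 2. Both notions are due to Lafforgue [Laf08, Laf09]. The first arose as an obstacle to his approach to the Baum–Connes conjecture, and the second led to the first superexpanders.

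The known sources of strong property (T) are of higher rank. They are lattices in higher rank simple groups [Laf08, Laf09, Lia, dLdlS, dlS] and lattices in $\widetilde A_2$-buildings [LSW]. Negative curvature, on the other hand, has been the main obstruction. A group with strong property (T) has bounded orbits on every hyperbolic graph of bounded degree [Laf08], so no infinite hyperbolic group has this property. Lajoinie-Dodel [LD] extended the latter statement to relatively hyperbolic groups.

This raises the question of whether strong property (T) excludes all non-elementary actions on hyperbolic spaces, or at least the acylindrical ones. As far as we know, the question has remained open, and the available evidence suggested a positive answer. Haettel [Hae] proved that higher rank lattices have no non-elementary actions on hyperbolic spaces. Druţu and Mackay [DM] proved that every acylindrically hyperbolic group has a uniformly Lipschitz affine action on $\ell^1$ with unbounded orbits (see also [Ver]). We show that the answer is negative.

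**Theorem 1.1.** *There exists a finitely presented acylindrically hyperbolic group with strong Banach property (T). Moreover, every finitely generated group $A$ embeds in a finitely generated acylindrically hyperbolic group $Q$ with strong Banach property (T), and $Q$ can be chosen finitely presented if $A$ is.*

We state three consequences.

**Corollary 1.2.** *There is a finitely presented acylindrically hyperbolic group $Q$ with the following property. For every Banach space $E$ of non-trivial type, there is $s>0$ such that every affine action of $Q$ on $E$ whose linear part satisfies $\|\pi(g)\|=O(e^{s|g|})$ has a fixed point.*

By the theorem of Druţu and Mackay, the assumption on the type cannot be dropped. The closest earlier result we know is due to Minasyan and Osin [MO]. They constructed a finitely generated acylindrically hyperbolic group whose *isometric* actions on $L^p$-spaces, $1\le p<\infty$, all have fixed points. Their group is a common quotient of infinitely many hyperbolic groups. That method does not provide a finite presentation, or the control of word lengths needed for representations of exponential growth.

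**Corollary 1.3.** *Every finitely generated acylindrically hyperbolic group has an acylindrically hyperbolic quotient with strong Banach property (T).*

**Corollary 1.4.** *The class of finitely generated groups with strong Banach property (T) contains:*

*(a) continuum many pairwise non-isomorphic groups;*

*(b) a finitely presented group with unsolvable word problem;*

*(c) a finitely presented group that is SQ-universal, has an infinite-dimensional space of homogeneous quasimorphisms, and acts non-elementarily on a quasi-tree.*

The proof of Theorem 1.1 starts with three copies $\Lambda_1,\Lambda_2,\Lambda_3$ of a cocompact lattice $\Lambda\le SL_3(\mathbb Q_p)$. We find a subset $\Sigma\subseteq\Lambda$ that supports Lafforgue's averaging operators but satisfies $\Sigma\Sigma^{-1}\ne\Lambda$. We then require that, for each $x\in\Sigma$, the copies of $x$ in $\Lambda_1$ and $\Lambda_2$ differ by an element of $\Lambda_3$. Averaging a $\Lambda_3$-invariant vector over $\Lambda_1$ now gives the same result as averaging it over $\Lambda_2$. Hence the average is invariant under $N=\langle\Lambda_1,\Lambda_2\rangle$.

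The difficulty is to keep the action of $N$ non-elementary, since all these differences become elliptic. Here we use the main idea of Osin's paper [Osi]: one may add to a relative generating set all elements that have no separating cosets, and a hyperbolically embedded subgroup stays hyperbolically embedded. An element missing from $\Sigma\Sigma^{-1}$ yields a hyperbolically embedded subgroup for which our differences generate a subgroup with no separating cosets at all.

The remaining tools are Higman's embedding theorem [Hig] and Hull's small cancellation theorem [Hul]. The latter provides a quotient onto which $N$ surjects, a device that goes back to Gromov and Olshanskii and is also used in [MO]. Products of averaging projections were used earlier to prove Banach versions of property (T) by Oppenheim [Opp].

Section 2 collects the results we quote. The analytic part of the argument is in Section 3, and Section 4 contains a combination theorem based on separating cosets. We prove Theorem 1.1 in Section 5 and the corollaries in Section 6.

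## 2. Preliminaries

**2.1. Strong property (T).** Let $G$ be a finitely generated group with word length $|\cdot|$. By a *measure* on $G$ we mean a finitely supported function $m\colon G\to\mathbb R$. It is *symmetric* if $m(g^{-1})=m(g)$ for all $g$. For a representation $\pi$ on a Banach space $E$, we put $\pi(m)=\sum_g m(g)\pi(g)$ and write $E^G$ for the subspace of invariant vectors.

A class $\mathcal E$ of Banach spaces has *non-trivial type* if, for some $q>1$, its members have Rademacher type $q$ with a common constant. Let $\mathrm{Rep}(G,\mathcal E,s,c)$ be the class of representations $\pi$ of $G$ on spaces from $\mathcal E$ such that $\|\pi(g)\|\le e^{s|g|+c}$ for all $g\in G$.

**Definition 2.1.** The group $G$ has *strong Banach property (T)* if for every class $\mathcal E$ of non-trivial type there is $s>0$ with the following property. For every $c\ge0$ there are symmetric measures $m_n$ such that $\pi(m_n)$ converges in norm to a projection onto the invariant vectors, uniformly in $\pi\in\mathrm{Rep}(G,\mathcal E,s,c)$.

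Restricting to the class of Hilbert spaces gives strong property (T). Every length function on $G$ is bounded by a multiple of $|\cdot|$. Hence these properties do not depend on the generating set and pass to quotients.

For the rest of the paper we fix a prime $p$ and a cocompact lattice $\Lambda\le SL_3(\mathbb Q_p)$, which exists by [BoH]. The group $\Lambda$ acts properly and cocompactly on a Euclidean building $\mathcal B$, which is a CAT(0) space. In particular, $\Lambda$ is finitely presented and has solvable word problem [BH]. It is Zariski dense, and it contains a non-abelian free subgroup by the Tits alternative. Let $B_n$ be the ball of radius $n$ about $1$ in $\Lambda$.

**Theorem 2.2** (Lafforgue [Laf09]; see also [dlS]). *For every class $\mathcal E$ of non-trivial type there are $s_0,\alpha>0$ with the following property. For every $c\ge0$ there are a constant $\kappa$ and symmetric measures $\nu_n$ supported in $B_n$ such that, for each $\pi\in\mathrm{Rep}(\Lambda,\mathcal E,s_0,c)$, there is a projection $\Pi$ onto the invariant vectors satisfying*
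$$\|\pi(\nu_n)-\Pi\|\le\kappa e^{-\alpha n}\qquad\text{for all } n\ge1 .$$

**Remark 2.3.** It matters below that $\alpha$ does not depend on $c$. Lafforgue proves the estimate in this form for functions $p_n$ on $SL_3(\mathbb Q_p)$ supported in balls of radius $n$. These may be taken symmetric, once $\mathcal E$ is enlarged to be closed under duality and complex conjugation. The estimate passes to $\Lambda$ by induction of representations. If $\Omega$ is a bounded fundamental domain of measure $1$, one applies it to the induced representation on $L^2(\Omega;E)$. This gives the measures $\gamma\mapsto\int_\Omega\int_\Omega p_n(x\gamma y^{-1})\,dx\,dy$, which are supported in balls of radius $O(n)$.

**2.2. Hyperbolically embedded subgroups and separating cosets.** Let $H\le K$, and let $X\subseteq K$ be such that $X\cup H$ generates $K$. A path in the Cayley graph $\Gamma(K,X\sqcup H)$ is *admissible* if it uses no edge that is labelled by a letter from $H$ and joins two vertices of $H$. For $h,h'\in H$, let $\widehat d(h,h')\in[0,\infty]$ be the least length of an admissible path between them. Following [DGO], we write $H\hookrightarrow_h(K,X)$ if $\Gamma(K,X\sqcup H)$ is hyperbolic and all $\widehat d$-balls of finite radius are finite. We write $H\hookrightarrow_hK$ if this holds for some $X$.

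Suppose that $H\hookrightarrow_h(K,X)$. A coset $kH$ is *$(f,g;D)$-separating* if some geodesic from $f$ to $g$ in $\Gamma(K,X\sqcup H)$ contains an $H$-labelled edge from $kh$ to $kh'$ with $\widehat d(h,h')>D$. The set of these cosets is denoted by $S(f,g;D)$.

**Theorem 2.4** ([Osi, Lemmas 4.5 and 5.8]). *Let $H\hookrightarrow_h(K,X)$. For all sufficiently large $D$, the following hold.*

*(a) Every geodesic from $f$ to $g$ contains an $H$-labelled edge in each coset from $S(f,g;D)$.*

*(b) If $Y=\{y\in K\mid S(1,y;D)=\emptyset\}$, then $H\hookrightarrow_h(K,Y)$.*

Recall that a group is *acylindrically hyperbolic* if it has a non-elementary acylindrical action on a hyperbolic space.

**Theorem 2.5** ([Osi, Theorems 1.1 and 1.4, Lemma 2.11, Corollary 7.2]).

*(a) A group acting acylindrically on a hyperbolic space has bounded orbits, or is virtually cyclic, or acts non-elementarily.*

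*(b) Let $g\in G$ be an element of infinite order lying in a virtually cyclic subgroup $H\hookrightarrow_hG$. Then $G$ has a generating set $\mathcal A$ such that $\Gamma(G,\mathcal A)$ is hyperbolic, the action on it is acylindrical, and $g$ is loxodromic.*

*(c) If $H\hookrightarrow_hG$ and $H\cap xHx^{-1}$ is infinite, then $x\in H$.*

*(d) A direct product of two infinite groups is not acylindrically hyperbolic.*

**Lemma 2.6** (Kapovich–Rafi [KR]; see [Osi, Lemma 5.5]). *Let $\Gamma'$ be obtained from a hyperbolic graph $\Gamma$ by adding edges. Suppose that the geodesics of $\Gamma$ whose endpoints are adjacent in $\Gamma'$ have uniformly bounded diameter in $\Gamma'$. Then $\Gamma'$ is hyperbolic.*

**2.3. Small cancellation quotients.** Suppose that $\Gamma(G,\mathcal A)$ is hyperbolic and that $G$ acts on it acylindrically. A subgroup $N\le G$ is *suitable* if it acts non-elementarily and normalizes no non-trivial finite subgroup of $G$.

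**Theorem 2.7** (Hull [Hul, Theorem 1.5 and Corollary 1.6]).

*(a) Let $N\le G$ be suitable, let $t_1,\dots,t_m\in G$, and let $r>0$. Then there is an epimorphism $\eta$ from $G$ onto an acylindrically hyperbolic group such that $\eta(t_i)\in\eta(N)$ for all $i$, and $\eta$ is injective on the ball of radius $r$ about $1$ in $\Gamma(G,\mathcal A)$. The kernel of $\eta$ is the normal closure of a finite set.*

*(b) Any two finitely generated acylindrically hyperbolic groups have a common acylindrically hyperbolic quotient.*

The last assertion of (a) comes from Hull's construction, which adds one relation for each $t_i$.

## 3. A criterion for strong Banach property (T)

We first move the balls $B_n$ into a set that has a missing difference. The translations must have length $O(n)$, so that they do not destroy the convergence in Theorem 2.2.

**Lemma 3.1.** *There are $a,t\in\Lambda$ such that the set*
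$$\Sigma=\bigcup_{n\ge0}t^nB_n$$
*satisfies $a\notin\Sigma\Sigma^{-1}$.*

*Proof.* Let $t_0\in\Lambda$ have infinite order. Since the action on $\mathcal B$ is proper and cocompact, $t_0$ has an axis $\gamma\colon\mathbb R\to\mathcal B$, with $t_0\gamma(u)=\gamma(u+\tau)$ for some $\tau>0$. The stabilizer of $\gamma(+\infty)$ in $SL_3(\mathbb Q_p)$ is a proper parabolic subgroup. By Zariski density, some $a\in\Lambda$ does not fix $\gamma(+\infty)$.

The function $u\mapsto d(\gamma(u),a\gamma(u))$ is convex and unbounded on $[0,\infty)$. Hence it is at least $\varepsilon u-b$ for some $\varepsilon>0$ and some $b\ge d(\gamma(0),a\gamma(0))$. For $u,v\ge0$, the triangle inequality gives
$$d(\gamma(u),a\gamma(v))\ge|u-v|-b,\qquad d(\gamma(u),a\gamma(v))\ge\varepsilon\max\{u,v\}-b-|u-v|.$$
Averaging these inequalities, we get $d(\gamma(u),a\gamma(v))\ge\varepsilon(u+v)/4-b$.

The orbit map $x\mapsto x\gamma(0)$ is Lipschitz. So if $t$ is a sufficiently high power of $t_0$, then
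$$|t^{-k}at^{l}|>k+l\qquad\text{for all }k,l\ge0 .\tag{1}$$
For $k=l=0$ this just says that $a\ne1$. If $a\in t^kB_k(t^lB_l)^{-1}$, then $t^{-k}at^l\in B_{k+l}$, contrary to (1). ∎

We fix $a$, $t$ and $\Sigma$ from now on. Note that they do not depend on a class of Banach spaces.

**Proposition 3.2.** *Let $Q$ be a group and let $\phi_1,\phi_2,\phi_3\colon\Lambda\to Q$ be homomorphisms such that*

*(a) $Q$ is generated by $\phi_1(\Lambda)\cup\phi_2(\Lambda)$;*

*(b) $\phi_1(x)^{-1}\phi_2(x)\in\phi_3(\Lambda)$ for every $x\in\Sigma$.*

*Then $Q$ has strong Banach property (T).*

*Proof.* By (a), $Q$ is finitely generated. Choose $\lambda\ge1$ such that $|\phi_i(x)|\le\lambda|x|$ for all $i$ and all $x\in\Lambda$. Given a class $\mathcal E$ of non-trivial type, take $s_0$ and $\alpha$ from Theorem 2.2 and put
$$s=\frac1\lambda\min\Big\{s_0,\ \frac{\alpha}{2|t|}\Big\}.$$
Fix $c\ge0$, and let $\kappa$ and $\nu_n$ be as in that theorem.

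Let $\pi\in\mathrm{Rep}(Q,\mathcal E,s,c)$ be a representation on $E$. Then $\pi_i=\pi\circ\phi_i$ belongs to $\mathrm{Rep}(\Lambda,\mathcal E,s_0,c)$. Hence there are projections $\Pi_i$ onto $E^{\phi_i(\Lambda)}$ such that
$$\|\pi_i(\nu_n)-\Pi_i\|\le\kappa e^{-\alpha n}.\tag{2}$$
Taking $n=1$ shows that $\|\Pi_i\|$ is bounded independently of $\pi$.

The measure $\mu_n=\delta_{t^n}*\nu_n$ is supported in $\Sigma$. Since $\pi_i(t^n)\Pi_i=\Pi_i$, we have
$$\|\pi_i(\mu_n)-\Pi_i\|\le\|\pi_i(t^n)\|\,\kappa e^{-\alpha n}\le\kappa e^{c}e^{-\alpha n/2}.\tag{3}$$
By (b), every $x\in\Sigma$ satisfies
$$\pi_2(x)\Pi_3=\pi_1(x)\,\pi\big(\phi_1(x)^{-1}\phi_2(x)\big)\Pi_3=\pi_1(x)\Pi_3 .$$
Hence $\pi_1(\mu_n)\Pi_3=\pi_2(\mu_n)\Pi_3$ for all $n$. Letting $n\to\infty$ and using (3), we obtain
$$\Pi_1\Pi_3=\Pi_2\Pi_3 .$$

Call this operator $\Pi$. Its range lies in $E^{\phi_1(\Lambda)}\cap E^{\phi_2(\Lambda)}$, which equals $E^Q$ by (a). It is the identity on $E^Q$, since each $\Pi_i$ is. Thus $\Pi$ is a projection onto $E^Q$, and $\Pi_3\Pi_1\Pi_3=\Pi$.

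The measures $m_n=\phi_3(\nu_n)*\phi_1(\nu_n)*\phi_3(\nu_n)$ are symmetric. By (2), $\|\pi(m_n)-\Pi\|=O(e^{-\alpha n})$ uniformly in $\pi$. ∎

## 4. Amalgams over subgroups without separating cosets

Condition (b) of Proposition 3.2 will be arranged by attaching a copy of $\Lambda$ along a free subgroup. The next result shows that a hyperbolically embedded subgroup survives this operation if its cosets never separate two elements of the amalgamated subgroup. We do not assume that the amalgamated subgroup is malnormal.

**Proposition 4.1.** *Let $H\hookrightarrow_h(K,X)$ and let $D$ be as in Theorem 2.4. Let $F\le K$ be a subgroup such that $S(1,f;D)=\emptyset$ for all $f\in F$. Then $H\hookrightarrow_hK*_FM$ for every group $M$ containing $F$.*

*Proof.* Let $Y$ be the set from Theorem 2.4(b) and let $\Gamma=\Gamma(K,Y\sqcup H)$. Then $H\hookrightarrow_h(K,Y)$ and $F\subseteq Y$. Thus every coset $kF$ has diameter at most $1$ in $\Gamma$. Put
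$$P=K*_FM,\qquad \Gamma_P=\Gamma\big(P,(Y\cup M)\sqcup H\big).$$
We show that $H\hookrightarrow_h(P,Y\cup M)$.

*Hyperbolicity.* Let $\Delta$ be the graph with vertex set $P\sqcup P/M$. Its edges are the edges of $\Gamma_P$ labelled by $Y\sqcup H$, together with an edge from each $x\in P$ to the vertex $xM$. The inclusion $P\to\Delta$ is a quasi-isometry from $\Gamma_P$ to $\Delta$.

For a coset $xK$, let $\Delta_{xK}$ be the subgraph spanned by $xK$ and the vertices $xkM$, $k\in K$. Since $K\cap M=F$, this is a copy of $\Gamma$ with one cone vertex added over each coset of $F$. These cosets have diameter at most $1$, so $\Delta_{xK}$ is quasi-isometric to $\Gamma$ and is therefore hyperbolic.

The subgraphs $\Delta_{xK}$ are pairwise isomorphic, cover $\Delta$, and meet only in cone vertices. Their incidence graph with the cone vertices is the Bass–Serre tree of $P$. Consequently, every geodesic triangle in $\Delta$ is a union of geodesic bigons and at most one geodesic triangle, each lying in a single $\Delta_{xK}$. So $\Delta$ and $\Gamma_P$ are hyperbolic.

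*Local finiteness.* Define $\rho\colon P\to K$ as follows. On $K$ it is the identity. If $x\notin K$, the geodesic from $K$ to $xK$ in the Bass–Serre tree begins with an edge $kF$, and we let $\rho(x)$ be a fixed representative of the coset $kF$.

We claim that if an edge of $\Gamma_P$ does not belong to $\Gamma$, then $\rho$ sends its endpoints into a single coset of $F$. If the label is in $Y\sqcup H$, both endpoints lie in the same coset $xK\ne K$, so they have the same image. If the label is in $M$, both endpoints lie in one coset $xM$. When $xM=kM$ for some $k\in K$, both images lie in $kF$. Otherwise the images coincide. This proves the claim.

Now take an admissible path in $\Gamma_P$ between two elements of $H$, and apply $\rho$ to its vertices. Keep the edges that belong to $\Gamma$, and replace each of the others by an edge labelled by an element of $F\subseteq Y$. The result is an admissible path in $\Gamma$ with the same endpoints and no greater length. Since $H\hookrightarrow_h(K,Y)$, the relative metric on $H$ defined by $\Gamma_P$ has finite balls. ∎

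## 5. Proof of Theorem 1.1

Condition (b) of Proposition 3.2 consists of infinitely many relations. The following lemma will let us obtain all of them from one finitely generated subgroup, while keeping track of the missing difference $a$.

**Lemma 5.1.** *There is a finitely presented group $W$ containing $\Lambda$, an infinite cyclic subgroup $C$, and a free subgroup $J$ of rank $2$ such that*

*(a) $\Sigma\subseteq CJ$;*

*(b) $C\cap J=\{1\}$;*

*(c) $a\notin CJC$;*

*(d) $C\cap aCa^{-1}=\{1\}$.*

*Proof.* Since $\Lambda$ has solvable word problem, there is a computable enumeration $x_0=1,x_1,x_2,\dots$ of $\Sigma$ without repetitions. Let $C=\langle z\rangle$ be infinite cyclic and put
$$U=\Lambda*C,\qquad y_n=z^{-n}x_n,\qquad J_0=\langle y_1,y_2,\dots\rangle\le U .$$
Note that $y_0=1$.

Consider a non-empty reduced word in $y_1^{\pm1},y_2^{\pm1},\dots$. By inserting letters $y_0^{\pm1}$, we can write it as $y_{n_1}y_{n_2}^{-1}\cdots y_{n_{2k-1}}y_{n_{2k}}^{-1}$ with $k\ge1$ and $n_i\ne n_{i+1}$ for all $i$. In $U$ it equals
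$$z^{-n_1}\,(x_{n_1}x_{n_2}^{-1})\,z^{n_2-n_3}\,(x_{n_3}x_{n_4}^{-1})\cdots(x_{n_{2k-1}}x_{n_{2k}}^{-1})\,z^{n_{2k}} .$$
All syllables here are non-trivial, except possibly the first and the last. Thus the normal form has $k\ge1$ syllables from $\Lambda$, and all of them belong to $\Sigma\Sigma^{-1}$. It follows that $J_0$ is free on $y_1,y_2,\dots$ and that
$$C\cap J_0=\{1\},\qquad a\notin CJ_0C.\tag{4}$$

Let $J$ be free on $u,v$. Embed $J_0$ in $J$ by $y_n\mapsto u^nvu^{-n}$ for $n\ge1$, and put $V=U*_{J_0}J$. This group is finitely generated and recursively presented. By Higman's theorem [Hig], it embeds in a finitely presented group $W$.

Property (a) holds because $x_n=z^ny_n$. Properties (b) and (c) follow from (4), since $U\cap J=J_0$ and $C\cup\{a\}\subseteq U$. Property (d) already holds in $U$. ∎

Let $A$ be a finitely generated group. We replace $W$ by $W\times A$, which does not affect (a)–(d). Now $W$ is finitely generated, and it is finitely presented if $A$ is.

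Take two copies $W_1,W_2$ of $W$. We write $w^{(i)}$, $\Lambda_i$ and $J_i$ for the copies in $W_i$ of an element $w$ and of the subgroups $\Lambda$ and $J$. Identify the two copies of $C$ by the identity map and put
$$K=W_1*_CW_2,\qquad X=W_1\cup W_2,\qquad F=\langle J_1,J_2\rangle,\qquad g=a^{(1)}a^{(2)} .$$
If $x\in\Sigma$, then $x=cj$ with $c\in C$ and $j\in J$. Therefore
$$(x^{(1)})^{-1}x^{(2)}=(j^{(1)})^{-1}j^{(2)}\in F.\tag{5}$$

Let $T$ be the Bass–Serre tree of $K$, let $e$ be the edge joining the vertices $W_1$ and $W_2$, and let $o$ be the midpoint of $e$. Two distinct adjacent edges have the form $ke$ and $kwe$, with $w\in W_i\setminus C$ for some $i$. We call the double coset $CwC$ the *turn* from the first edge to the second. Turns are well defined and invariant under $K$.

Since $a\notin C$, the edges $\dots,e,\ a^{(1)}e,\ ge,\ ga^{(1)}e,\dots$ form a line $L$, along which $g$ translates by $2$. Every turn of $L$, in either direction, has the form $C(a^{(i)})^{\pm1}C$. Let $H$ be the setwise stabilizer of $L$ in $K$.

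**Lemma 5.2.**

*(a) $H$ acts faithfully on $L$. In particular, $H$ is virtually cyclic.*

*(b) If $k\in K\setminus H$, then $kL\cap L$ has length at most $3$.*

*(c) $F=J_1*J_2$ is free of rank $4$. If $f\in F$ has syllable length $n$, then $d_T(o,fo)=n$, and the intersection of $[o,fo]$ with any translate of $L$ has length at most $1$.*

*Proof.* By Lemma 5.1(d), only the identity fixes two consecutive edges of $L$. This gives (a).

Suppose that $kL\cap L$ contains four consecutive edges, ordered in the direction of translation of $g$. Then $g$ and one of the elements $kg^{\pm1}k^{-1}$ both carry the first two of these edges to the last two. So these two elements are equal, and their axes $L$ and $kL$ coincide. This proves (b).

Let $f=j_1\cdots j_n$, where the $j_r$ are non-trivial and come alternately from $J_1$ and $J_2$. By Lemma 5.1(b), no $j_r$ lies in $C$. Hence the edges $e,\ j_1e,\ j_1j_2e,\dots,fe$ form a geodesic. This shows that $F=J_1*J_2$ and $d_T(o,fo)=n$.

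Every turn of this geodesic is contained in $CJ_1C$ or $CJ_2C$. By Lemma 5.1(c), none of them is a turn of $L$. So the geodesic cannot share two consecutive edges with a translate of $L$. ∎

**Lemma 5.3.** *We have $H\hookrightarrow_h(K,X)$. Moreover, if $D$ is as in Theorem 2.4, then $S(1,f;D)=\emptyset$ for all $f\in F$.*

*Proof.* For every $k\in K$ we have
$$d_T(o,ko)\le|k|_X\le d_T(o,ko)+1.\tag{6}$$
Thus $\Gamma(K,X)$ is quasi-isometric to $T$ and is hyperbolic.

Let $k$ be a vertex of a geodesic in $\Gamma(K,X)$ from $1$ to some $h\in H$. By (6),
$$d_T(o,ko)+d_T(ko,ho)\le d_T(o,ho)+1 .$$
So $ko$ is within $1/2$ of $[o,ho]\subseteq L$, and hence within $3/2$ of $\langle g\rangle o$. By (6) again, $k$ is within distance $2$ of $H$ in $\Gamma(K,X)$. The geodesic therefore has uniformly bounded diameter in $\Gamma(K,X\sqcup H)$. By Lemma 2.6, the latter graph is hyperbolic.

For a segment or line $I\subseteq T$, let $\mathrm{pr}_I\colon T\to I$ be the nearest point projection. Consider the map $k\mapsto\mathrm{pr}_I(ko)$ on the vertices of $\Gamma(K,X\sqcup H)$.

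- Along an edge labelled by $X$, its value moves by at most $1$.
- Along an $H$-labelled edge in a coset $kH$, its value moves by at most the length of $I\cap kL$, taken to be $0$ if the intersection is empty. Indeed, $kHo\subseteq kL$.

First take $I=L$. Every $H$-labelled edge of an admissible path lies in a coset $kH\ne H$. By Lemma 5.2(b), we get $d_T(o,ho)\le3\,\widehat d(1,h)$ for all $h\in H$. Since $H$ acts faithfully on the simplicial line $L$, the $\widehat d$-balls are finite. Thus $H\hookrightarrow_h(K,X)$.

Now take $I=[o,fo]$, where $f=j_1\cdots j_n\in F$ has syllable length $n$. By Lemma 5.2(c), every path from $1$ to $f$ in $\Gamma(K,X\sqcup H)$ has length at least $n$. Hence the path labelled by the letters $j_1,\dots,j_n\in X$ is a geodesic. It has no $H$-labelled edges, so $S(1,f;D)=\emptyset$ by Theorem 2.4(a). ∎

*Proof of Theorem 1.1.* Embed the free group $F$ in a third copy $\Lambda_3$ of $\Lambda$, and let
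$$P=K*_F\Lambda_3,\qquad N=\langle\Lambda_1,\Lambda_2\rangle\le P .$$
The group $P$ is finitely generated. Since $C$ and $F$ are finitely generated, $P$ is finitely presented whenever $A$ is.

By Lemma 5.3 and Proposition 4.1, $H\hookrightarrow_hP$. By Lemma 5.2(a) and Theorem 2.5(b), $P$ acts acylindrically on a hyperbolic Cayley graph $\Gamma(P,\mathcal A)$ on which $g$ is loxodromic.

We check that $N$ is suitable. It contains $g$ and is not virtually cyclic, so it acts non-elementarily by Theorem 2.5(a). Let $R\le P$ be a finite subgroup normalized by $N$. Some non-trivial power of $g$ centralizes $R$, so $R\le H$ by Theorem 2.5(c). An isometry of a line that has finite order and commutes with a non-trivial translation is the identity. Hence $R=\{1\}$ by Lemma 5.2(a).

Next, the copy of $A$ in $W_1$ is bounded in $\Gamma(P,\mathcal A)$. This is clear if $A$ is finite. If $A$ is infinite, then $\Lambda_1\times A$ is not virtually cyclic, and it is not acylindrically hyperbolic by Theorem 2.5(d). So it has bounded orbits by Theorem 2.5(a).

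Apply Theorem 2.7(a) to $N$, a finite generating set of $P$, and a ball containing $A$. We obtain an epimorphism $\eta\colon P\to Q$ such that $Q$ is acylindrically hyperbolic, $\eta(N)=Q$, and $\eta$ is injective on $A$. If $A$ is finitely presented, then so is $Q$.

Let $\phi_i$ be the composition $\Lambda\to\Lambda_i\to Q$. Condition (a) of Proposition 3.2 holds because $\eta(N)=Q$. Condition (b) holds by (5), since $F\le\Lambda_3$. Thus $Q$ has strong Banach property (T). ∎

## 6. Some applications

Throughout this section, $Q$ is a finitely presented acylindrically hyperbolic group with strong Banach property (T).

*Proof of Corollary 1.2.* After complexifying, we may assume that $E$ is a complex space. The class $\{E\oplus\mathbb C,\ \mathbb C\}$ has non-trivial type. Let $2s$ be the corresponding constant from Definition 2.1.

Consider an affine action $g\cdot v=\pi(g)v+b(g)$ with $\|\pi(g)\|=O(e^{s|g|})$. The cocycle identity gives $\|b(g)\|=O(|g|e^{s|g|})$. Hence the representation
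$$\widetilde\pi(g)(v,\zeta)=(\pi(g)v+\zeta b(g),\ \zeta)$$
satisfies $\|\widetilde\pi(g)\|\le e^{2s|g|+c}$ for some $c\ge0$.

Let $m_n$ be the measures given by Definition 2.1. Applying that definition to the trivial representation on $\mathbb C$ shows that their total masses tend to $1$. So $\widetilde\pi(m_n)(0,1)$ converges to an invariant vector of the form $(v,1)$, and $v$ is a fixed point. ∎

*Proof of Corollary 1.3.* By Theorem 2.7(b), the given group and $Q$ have a common acylindrically hyperbolic quotient. It inherits strong Banach property (T) from $Q$. ∎

*Proof of Corollary 1.4.* There are continuum many isomorphism types of finitely generated groups, and a countable group has only countably many finitely generated subgroups. So (a) follows from Theorem 1.1.

For (b), apply Theorem 1.1 to a finitely presented group $A$ with unsolvable word problem.

For (c), take $Q$ itself. Every acylindrically hyperbolic group is SQ-universal [DGO], has an infinite-dimensional space of homogeneous quasimorphisms [BF], and acts non-elementarily on a quasi-tree [Bal]. ∎

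Theorem 1.1 does not decide whether mapping class groups or the groups $Out(F_n)$ have strong property (T). It shows that a proof that they do not would have to use more than their acylindrical hyperbolicity.
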